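# Long mollifiers beyond the Riemann hypothesis: the sharp bound and the spacing of zeros

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bettin and Gonek showed that Farmer's $\theta=\infty$ conjecture implies the Riemann hypothesis (RH). We prove a sharp converse: under RH, the second moment of $\zeta$ mollified by Levinson's mollifier of length $T^\theta$ has order exactly $T$ for every $\theta>0$. We also strengthen their conclusion. The conjecture implies that a positive proportion of the normalized gaps between zeros lie below any given $\delta>0$, and that this proportion is $O(\delta^3)$. Finally, we deduce the conjecture from RH and the GUE hypothesis.

## 1. Introduction

For real $N>1$ let
$$M_N(s)=\sum_{n\le N}\frac{\mu(n)}{n^s}\Big(1-\frac{\log n}{\log N}\Big),\qquad I_N(T)=\int_0^T|\zeta M_N(\tfrac12+it)|^2\,dt .$$
Farmer's **$\theta=\infty$ conjecture** [Fa], in the form stated in [BG], is
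$$\lim_{T\to\infty}\frac{I_{T^\theta}(T)}{T}=1+\frac1\theta\qquad\text{for every fixed }\theta>0. \tag{1.1}$$

### Previous results

Levinson [Le] proved (1.1) for $\theta<1/2$, and Conrey [Co1] reached $\theta<4/7$. Radziwiłł [Ra] gave lower bounds for all $\theta$. Bettin and Gonek [BG] proved that if $I_N(T)\ll_\varepsilon T^{1+\varepsilon}$ for $2\le N\le T^\theta$, then $\zeta(s)\ne0$ for $\Re s>\frac12+\frac1{2\theta}$. In particular (1.1) implies RH. This was extended to automorphic $L$-functions in [DWZ].

In November 2026 Alpöge, with Claude, released a formal proof of RH; see [Ba]. We keep RH as an explicit hypothesis, so nothing below depends on that work. In view of it, however, a better zero-free half-plane would no longer be an improvement. Two questions remain.

*How much of (1.1) follows from RH?* Littlewood's estimates give $I_{T^\theta}(T)\ll T^{1+\varepsilon}$. I know of no earlier bound $O(T)$ for large $\theta$. The direct approach needs negative moments of $\zeta$ at distance $1/\log T$ from the critical line. There, sharp bounds for the mean of $|\zeta|^{-2k}$ are known only for $k<1/2$ [BFH].

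*What does (1.1) imply beyond RH?* Farmer argued that a stronger conjecture, with shift parameters, implies Montgomery's pair correlation conjecture. That argument does not apply to the unshifted statement (1.1). Under RH, the lower limit of the normalized gaps between zeros is known to be at most $1/2$ [BH], and at least $71.27\%$ of the zeros are known to be simple [Xu]. The Alternative Hypothesis, that normalized gaps concentrate on half-integers, is compatible with the known correlations [LR].

### New results

**Theorem 1.** *Assume RH and fix $1\le q<3$. As $T\to\infty$, uniformly for $\theta$ in any compact subset of $(0,\infty)$,*
$$\int_0^T|\zeta M_{T^\theta}(\tfrac12+it)|^q\,dt\asymp T .$$
*Consequently, RH is equivalent to the statement that $I_{T^\theta}(T)\asymp_\theta T$ for every $\theta>0$.*

Let $\gamma_1\le\gamma_2\le\cdots$ be the positive ordinates of the zeros, with multiplicity, and let $N(T)$ count those up to $T$.

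**Theorem 2.** *Assume (1.1). Then RH holds, and so do the following.*

*(a) For $0<\delta\le1$, with an absolute implied constant,*
$$\limsup_{T\to\infty}\frac{\#\{n:\gamma_n\le T,\ (\gamma_{n+1}-\gamma_n)\log T\le\delta\}}{N(T)}\ll\delta^3 .$$

*(b) For all $0<\alpha<\beta$,*
$$\liminf_{T\to\infty}\frac{\#\{n:\gamma_n\le T,\ \alpha<(\gamma_m-\gamma_n)\log T<\beta\text{ for some }m\}}{N(T)}>0 .$$

By (b), conjecture (1.1) implies that a positive proportion of the gaps are smaller than any fixed multiple of the mean spacing. It therefore refutes the Alternative Hypothesis.

The *GUE hypothesis* says that for every $k$ the $k$-level correlations of the rescaled zeros converge to those of the sine process [Ro, Conjecture 1.5].

**Theorem 3.** *RH and the GUE hypothesis imply (1.1).*

Under GUE the proportion in Theorem 2(a) has order $\delta^3$. So the exponent $3$ is best possible, unless GUE fails.

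A link between (1.1) and uniform versions of the ratios conjecture has long been known ([Fa], [Co2, §4.5], [CS, §5]). Theorem 3 uses only ratios with fixed shifts on the scale $1/\log T$, which Rodgers [Ro] derived from GUE. We do not prove (1.1) from RH alone.

### Method

We write $\zeta M_N$ as an integral of ratios of $\zeta$, along a contour that moves to the right near clusters of zeros. Contours of this kind were used for sums of $\mu(n)$ by Maier–Montgomery [MM] and Soundararajan [So1]. The moment estimates use ideas of Soundararajan [So2], Harper [Ha] and Rodgers [Ro]. For Theorems 2 and 3 we pass to a random entire function describing $\zeta$ locally, a viewpoint found in [CNN]. Theorem 2 rests on an exact identity for the zeros of this function, (6.8) below.

## 2. Preliminaries

Suppose $I_{T^\theta}(T)\ll_\theta T$ for every $\theta$. Then $I_N(1)\le I_N(N^{1/\theta})\ll_\theta N^{1/\theta}$. By [BG, §2], a zero with real part $\beta_0\ge\frac12$ satisfies
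$$x^{2\beta_0}\ll(\log x)^2\int_1^xI_N(1)\,dN\qquad(x\ge2).$$
Hence RH holds. This proves the implications toward RH in Theorems 1 and 2. **From now on we assume RH.**

Let $T$ be large, let $L=\log T$, and let $t$ be uniformly distributed on $[\sqrt T,T]$. We write $\mathbb E$, $\mathbb P$ and $\|\cdot\|_q$ accordingly. Put
$$\zeta_t(w)=\zeta\Big(\frac12+it+\frac wL\Big),\qquad F_t(w)=\frac{\zeta_t(0)}{\zeta_t(w)},\qquad y_t(\theta)=\zeta_t(0)\sum_n\frac{\mu(n)}{n^{1/2+it}}\Big(\theta-\frac{\log n}L\Big)_+ .$$
Thus $y_t(\theta)=\theta\,\zeta M_{T^\theta}(\frac12+it)$ for $\theta>0$, and $y_t(\theta)=0$ for $\theta\le0$.

Littlewood's bounds [Ti, §14.2] state that $\zeta(\sigma+i\tau)\ll(2+|\tau|)^\varepsilon$ for $\sigma\ge\frac12$ away from the pole. The same bound holds for $1/\zeta$ when $\sigma\ge\frac12+\eta$, for any fixed $\eta>0$. Perron's formula therefore gives, for real $\theta$,
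$$y_t(\theta)=\frac1{2\pi i}\int_{\Re w=\eta L}F_t(w)e^{\theta w}\frac{dw}{w^2}. \tag{2.1}$$
This holds for every real $t$, and implies
$$y_\tau(\theta)\ll_{\Theta,\varepsilon}(T+|\tau|)^\varepsilon\qquad(\tau\in\mathbb R,\ \theta\le\Theta). \tag{2.2}$$
So the range $0\le t\le\sqrt T$ is negligible, and (1.1) is equivalent to
$$\mathbb E|y_t(\theta)|^2\to\theta^2+\theta\qquad(\theta>0). \tag{2.3}$$

For $0\le\Re w\le L$ and $|\Im w|\le\sqrt T$, the Hadamard product and Stirling's formula give
$$\frac{\zeta_t'}{\zeta_t}(w)=\sum_\gamma\frac1{w-i(\gamma-t)L}+O(1), \tag{2.4}$$
with symmetric summation. Each term has nonnegative real part. Hence, with $C$ absolute,
$$|\zeta_t(b+iu)|\le e^{C(b'-b)}|\zeta_t(b'+iu)|\qquad(0\le b\le b'\le L,\ |u|\le\sqrt T). \tag{2.5}$$

We also use Selberg's formula [Ti, §14.21]. Let $2\le a\le L/2$, $x=T^{1/a}$ and $\sigma_a=\frac12+a/L$. There are weights $0\le\Lambda_x(n)\le\Lambda(n)$ such that, for $\sigma\ge\sigma_a$ and $\frac12\sqrt T\le\tau\le2T$,
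$$-\frac{\zeta'}{\zeta}(\sigma+i\tau)=\sum_{n\le x^2}\frac{\Lambda_x(n)}{n^{\sigma+i\tau}}+O\Big(x^{1/2-\sigma}(\log x)\big(a+|S_a(\tau)|\big)\Big), \tag{2.6}$$
where $S_a(\tau)=(\log x)^{-1}\sum_{n\le x^2}\Lambda_x(n)n^{-\sigma_a-i\tau}$.

**Lemma 1.** *Let $P(t)=\sum_{p\le X}c_pp^{-ijt}$ with $j\in\{1,2\}$, and let $V=\sum|c_p|^2$.*

*(i) If $k\ge1$ is an integer and $X^{jk}\le T$, then $\|P\|_{2k}\ll\sqrt{kV}$.*

*(ii) If $B\ge1$ and $X^{10jB}\le T$, then $\mathbb E\big[\mathbf 1_{|P|\le B}\,e^{2\Re P}\big]\ll e^V$.*

*Proof.* The mean value theorem gives $\mathbb E|\sum_{n\le T}a_nn^{-it}|^2\ll\sum|a_n|^2$. The squared moduli of the coefficients of $P^k$ sum to at most $k!V^k$. This proves (i). For $|z|\le B$ we have $|e^z|\le2|\sum_{k\le10B}z^k/k!|$. Different powers of $P$ are supported on disjoint sets of integers, so (ii) follows. ∎

## 3. Proof of Theorem 1

**Lemma 2.** *For $1\le U\le\sqrt T$ there are random variables $A_U$, nondecreasing in $U$ and with $1\le A_U\le3L/\log L$, and random functions $W_U(u)\ge0$, such that:*

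*(a) $\mathbb E\,e^{KA_U}\ll_{K,\varepsilon}U^\varepsilon$ for all $K,\varepsilon>0$;*

*(b) $|F_t(b+iu)|\le e^{Cb}\,W_U(u)$ for $|u|\le U$ and $A_U\le b\le L$, with $C$ absolute;*

*(c) $\big\|\int_{-U}^UW_U(u)\,du\big\|_m\ll_\varepsilon U^{(m+5)/4+\varepsilon}$ for $m=2,3$;*

*(d) $(\zeta_t'/\zeta_t)(A_U)\ll1$.*

*Proof.* Let $a_0$ be a large absolute integer and $a_1=\lceil2L/\log L\rceil$. For an integer $a\in[a_0,a_1]$, integrating (2.6) over $\sigma\ge\sigma_a$ gives
$$\log|\zeta(\sigma_a+i\tau)|=\Re\sum_{2\le n\le x^2}\frac{\Lambda_x(n)}{n^{\sigma_a+i\tau}\log n}+O\big(a+|S_a(\tau)|\big).$$
Let $P_a(\tau)$ be the part of this sum over primes $p\le T^{1/a^3}$. Let $Q_{a,1}$ be the part over the other primes, and $Q_{a,2}$ the part over squares of primes. Let $Q_{a,3}$ and $Q_{a,4}$ be the parts of $S_a$ over primes and over squares of primes. Higher prime powers contribute $O(1)$ to both sums, so
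$$\log|\zeta(\sigma_a+i\tau)|=\Re P_a(\tau)+O\Big(a+\sum_{j=1}^4|Q_{a,j}(\tau)|\Big). \tag{3.1}$$
Each $Q_{a,j}$ has length at most $T^{2/a}$. By Mertens' estimates, the squares of its coefficients sum to $O(\log a)$.

Put
$$D(u)=\sum_{p\le T}\frac{1-\cos(u\log p/L)}p=\log\Big|\frac{\zeta(1+1/L)}{\zeta(1+(1+iu)/L)}\Big|+O(1).$$
The classical bounds for $\zeta^{\pm1}$ near the line $\Re s=1$ give
$$D(u)=\log\min(1+|u|,L)+O\big(\log\log(16+|u|)\big). \tag{3.2}$$

Call $t$ *$(a,U)$-good* if, for all $|u|\le U$ and $1\le j\le 4$,
$$|Q_{a,j}(t+u/L)|\le a\qquad\text{and}\qquad|P_a(t)-P_a(t+u/L)|\le a^2 .$$
For $a=a_1$ these polynomials have length at most $L$ and are $O(\sqrt L)$, so every $t$ is good. Let $A=A_U$ be the least $a\ge a_0$ for which $t$ is $(a,U)$-good, and put
$$W_U(u)=A^{-1}\exp\Re\big(P_A(t)-P_A(t+u/L)\big).$$
Clearly $A_U$ is nondecreasing in $U$. By (2.5),
$$|F_t(b+iu)|\le e^{O(b)}\,|\zeta_t(A)/\zeta_t(A+iu)|,$$
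so (b) follows from (3.1). Part (d) is (2.6) at $\sigma=\sigma_A$.

*Proof of (a).* We claim that
$$\mathbb P(A_U>a)\ll U a^{-a/4}\qquad(a_0\le a\le a_1). \tag{3.3}$$
This is trivial if $\log2U>a^2$, so suppose $\log 2U\le a^2$. Take $k=\lfloor a/2\rfloor$. On a unit interval $J$ we have $\sup_J|g|\le\int_J(|g|+|g'|)$. Differentiation in $u$ multiplies the coefficients of our polynomials by factors of size $(\log n)/L\le1$. For $J\subset[-U,U]$, Lemma 1(i) and (3.2) therefore give
$$\Big\|\sup_{u\in J}|Q_{a,j}(t+u/L)|\Big\|_{2k}\ll\sqrt{a\log a},$$
$$\Big\|\sup_{u\in J}|P_a(t)-P_a(t+u/L)|\Big\|_{2k}\ll\sqrt{a\log2U}\le a^{3/2}.$$
Apply Markov's inequality on $O(U)$ such intervals. The probability that $t$ is not $(a,U)$-good is then $\ll U(C\log a/a)^k$. This proves (3.3) if $a_0$ is large enough.

By (3.3), $\mathbb Ee^{KA_U}\ll_KU$ for every $K$. For $0<\varepsilon<1$, Jensen's inequality gives $\mathbb Ee^{KA_U}\le(\mathbb Ee^{KA_U/\varepsilon})^\varepsilon\ll U^\varepsilon$.

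*Proof of (c).* Let $|u_1|,\dots,|u_m|\le U$. On the event $A=a$ we have $\prod_jW_U(u_j)=a^{-m}e^{2\Re P}$, where
$$P=\tfrac12\sum_{j\le m}\big(P_a(t)-P_a(t+u_j/L)\big),\qquad|P|\le\tfrac32a^2 .$$
Lemma 1(ii) applies, since $15a^2\le a^3$. Here
$$V\le\frac14\sum_{p\le T}\frac1p\Big|\sum_{j\le m}\big(1-p^{-iu_j/L}\big)\Big|^2=\frac m2\sum_jD(u_j)-\frac12\sum_{j<l}D(u_j-u_l).$$
Let $U_*=\min(U,L)$. For $|u|\le2U$, (3.2) gives
$$U^{-\varepsilon}U_*\,|u|/U\ll e^{D(u)}\ll U^\varepsilon U_* .$$
Summing over $a$, and using $\sum a^{-m}<\infty$, we obtain
$$\mathbb E\prod_{j\le m}W_U(u_j)\ll U^\varepsilon\,U_*^{m(m+1)/4}\prod_{j<l}\Big|\frac{u_j-u_l}U\Big|^{-1/2}.$$
The function $\prod_{j<l}|v_j-v_l|^{-1/2}$ is integrable on $[-1,1]^m$ for $m=2,3$. Hence $\mathbb E(\int_{-U}^U W_U)^m\ll U^{m+m(m+1)/4+\varepsilon}$, which is (c). ∎

### The contour

Fix $\Theta\ge1$ and $2\le q<3$, and let $\eta>0$ be small in terms of them. Set $A_U=\eta L$ for $U>\sqrt T$. Let $\Gamma$ be the upward polygonal path through the points
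$$A_{2U}\pm iU,\qquad U=1,2,4,\dots.$$
It lies in $\Re w\ge1$ and agrees with the line $\Re w=\eta L$ outside a compact set. So (2.1) holds with $\Gamma$ as the path.

Let $\Gamma_2$ be the part of $\Gamma$ with $|\Im w|\le2$. For $U=4,8,\dots$, let $\Gamma_U$ be the part with $U/2\le|\Im w|\le U$. On $\Gamma_U$ we have $A_U\le\Re w\le A_{2U}$.

**Proposition 3.** *There is $\kappa=\kappa(q)\in(0,\frac12)$ such that, for $U=2,4,8,\dots$,*
$$\Big\|\int_{\Gamma_U}|F_t(w)|\,e^{\Theta\Re w}\,\frac{|dw|}{|w|^2}\Big\|_q\ll_{q,\Theta}U^{-\kappa}.$$

*Proof.* Suppose $U>\sqrt T$. Then $\Re w=\eta L$ on $\Gamma_U$, and Littlewood's bounds show that the integral is $O(U^{-1+(2\Theta+1)\eta})$.

Suppose $U\le\sqrt T$. On $\Gamma_U$ we have $|w|\gg U$ and $|dw|\le(1+A_{2U})\,du$, where $u=\Im w$. By Lemma 2(b) the integral is
$$\ll U^{-2}e^{KA_{2U}}\int_{-U}^UW_U(u)\,du,\qquad K=C+\Theta+1 .$$
Fix $q'\in(q,3)$. The exponents in Lemma 2(c) are $7/4$ and $2$. Interpolating gives $\|\int W_U\|_{q'}\ll U^{2-2\kappa}$ for some $\kappa\in(0,\frac12)$.

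For each fixed $r$ we have $\|e^{KA_{2U}}\|_r\ll U^{2K\eta}$. This follows from Lemma 2(a) if $2U\le\sqrt T$, and from $T<(2U)^2$ otherwise. Hölder's inequality completes the proof when $\eta$ is small. ∎

For $w\in\Gamma_U$ and $\theta,\theta'\le\Theta-1$ we have
$$|e^{\theta w}-e^{\theta'w}|\ll|\theta-\theta'|^{\kappa/2}\,U^{\kappa/2}e^{\Theta\Re w}.$$
Sum Proposition 3 over $U$. Since $\Theta$ is arbitrary, for every compact interval $J$ we get
$$\Big\|\sup_{\theta\in J}|y_t(\theta)|+\sup_{\theta\ne\theta'\in J}\frac{|y_t(\theta)-y_t(\theta')|}{|\theta-\theta'|^{\kappa/2}}\Big\|_q\ll_{q,J}1 . \tag{3.4}$$
With (2.2), this gives the upper bound in Theorem 1.

For the lower bound, integrate $\zeta M_{T^\theta}$ around the rectangle $[\frac12,2]\times[\sqrt T,T]$. The horizontal sides contribute $O(T^\varepsilon)$, by the argument that gave (2.2). On the right side we integrate the Dirichlet series term by term. Thus $\mathbb E\,\zeta M_{T^\theta}(\frac12+it)\to1$, and Hölder's inequality gives the lower bound. Theorem 1 is proved. ∎

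## 4. Local limits

Part (i) of the next lemma is a locally uniform version of [Ro, Theorem 1.4].

**Lemma 4.** *(i) Let $\mathcal K\subset\mathbb C$ and $\mathcal K'\subset\mathbb C\setminus i\mathbb R$ be compact. Every moment of $\sup_{w\in\mathcal K,\,w'\in\mathcal K'}|\zeta_t(w)/\zeta_t(w')|$ is bounded as $T\to\infty$.*

*(ii) If $w_1,\dots,w_4$ are fixed and have positive real parts, then $\mathbb E\dfrac{\zeta_t(w_1)\zeta_t(w_2)}{\zeta_t(w_3)\zeta_t(w_4)}\to1$.*

*Proof.* (i) Write $A=A_1$ and $x_\gamma=(\gamma-t)L$. Lemma 2(d) and (2.4) give $\sum_\gamma A/(A^2+x_\gamma^2)\ll1$. For $w$ in a compact subset of $\Re w>0$ we have $|A-ix_\gamma|\ll A|w-ix_\gamma|$. Subtracting (2.4) at $A$ from (2.4) at $w$ gives
$$\frac{\zeta_t'}{\zeta_t}(w)\ll1+\sum_\gamma\frac{A^2}{A^2+x_\gamma^2}\ll A . \tag{4.1}$$
So the ratios on such a set are at most $e^{O(A)}$. The general case reduces to this one by (2.5) and the functional equation, which gives $|\zeta_t(-\bar w)|\asymp|\zeta_t(w)|$ for bounded $w$. Now apply Lemma 2(a).

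(ii) For $\frac12\sqrt T\le\tau\le 2T$ and $\frac12\le\sigma\le2$,
$$\frac{\zeta'}{\zeta}(\sigma+i\tau)=\sum_{|\gamma-\tau|\le1}\frac1{\sigma+i\tau-\rho}+O(L).$$
The sum has $O(L)$ terms, of which $O(L/\log L)$ have $|\gamma-\tau|\le1/\log L$ [Ti, §§9.6, 14.13]. Hence $\zeta'/\zeta\ll_cL^2/\log L$ for $\sigma\ge\frac12+c/L$. The ratio in (ii), as a function of $s=\frac12+it$, is therefore $T^{o(1)}$ on the horizontal sides of the rectangle $[\frac12,2]\times[\sqrt T,T]$. Move the integral to $\Re s=2$ and integrate term by term. ∎

Define the entire function
$$Z_t(v)=c_t\,e^{-iv/2}(s-1)\zeta(s),\qquad s=\tfrac12+it-iv/L,$$
with $c_t$ chosen so that $Z_t(i)=1$. Its zeros in $|v|<\sqrt T$ are the real numbers $(t-\gamma)L$ in that disc.

By Lemma 4(i), (3.4), and the theorems of Montel and Arzelà–Ascoli, the pairs $(Z_t,y_t)$ are tight for locally uniform convergence. So every sequence $T\to\infty$ has a subsequence along which they converge in law. We call any such limit $(Z,y)$ a *local limit*.

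Along the subsequence, $F_t(w)$ converges jointly to
$$F(w)=e^{w/2}Z(0)/Z(iw)\qquad(\Re w>0).$$
Since (3.4) holds with some $q>2$, uniform integrability gives
$$\mathbb E|y_t(\theta)|^2\to\mathbb E|y(\theta)|^2,\quad\text{and the limit is continuous in }\theta. \tag{4.2}$$

We have $\log t/L\to1$ in probability, so the functional equation gives $|Z(\bar v)|=|Z(v)|$. After multiplying $Z$ by a random constant, we may assume that $Z$ is real on $\mathbb R$. Every expectation below is of a quantity unchanged by rescaling $Z$.

**Lemma 5.** *Every local limit has the following properties.*

*(a) (Stationarity.) For real $h$, $Z(\cdot+h)$ has the same law as $Z$, up to a scalar factor.*

*(b) All zeros of $Z$ are real. The expected number in an interval $J$ is at most $|J|/2\pi$.*

*(c) The supremum of $|Z(u)/Z(v)|$, over $u$ in a compact subset of $\mathbb C$ and $v$ in a compact subset of $\mathbb C\setminus\mathbb R$, has all moments finite. For $u,u'\in\mathbb C$ and $\Im v,\Im v'>0$,*
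$$\mathbb E\frac{Z(u)Z(u')}{Z(v)Z(v')}=e^{-i(u+u'-v-v')/2}. \tag{4.3}$$

*(d) Almost surely $Z$ has exponential type bounded by an absolute constant.*

*Proof.* (a) Replacing $t$ by $t-h/L$ changes its law by $o(1)$ in total variation.

(b) Use Hurwitz's theorem, Fatou's lemma and $N(T)\sim TL/2\pi$.

(c) This follows from Lemma 4. Formula (4.3) is obtained first for $\Im u,\Im u'>0$, and then for all $u,u'$ by analyticity.

(d) We claim that $\mathbb E|(Z'/Z)(u+ib)+i/2|\ll1/b$ for real $u$ and $b\ge1$. By (a) and Fatou's lemma, it suffices to bound $\limsup\mathbb E|(\zeta_t'/\zeta_t)(b)|$. For $b\le a_0$ use (4.1). For $b\ge a_0$, (2.6) with $a=a_0$ and the mean value theorem give the bound
$$\frac1L\Big(\sum_n\frac{\Lambda(n)^2}{n^{1+2b/L}}\Big)^{1/2}+e^{-b/a_0}\ll\frac1b .$$
Now integrate $Z'/Z$ from $i$ to $2^ki$, and then horizontally. We find that
$$\max_{|u|\le2^k}\log|Z(u+2^ki)/Z(i)|\le2^{k-1}+Y_k,\qquad Y_k\ge0,\quad\mathbb EY_k\ll k .$$
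Almost surely $\sum Y_k/k^3<\infty$, so $Y_k=O(k^3)$. The limiting form of (2.5), together with $|Z(\bar v)|=|Z(v)|$, then gives $\log|Z(v)/Z(i)|\le C2^k+O(k^3)$ for $|v|\le2^k$, with $C$ absolute. ∎

## 5. Proof of Theorem 3

Assume GUE. Rodgers [Ro, Theorem 1.7] proved that, for fixed distinct real $\alpha_1,\alpha_2,\beta_1,\beta_2$ with $\beta_1\beta_2\neq0$,
$$\frac1T\int_T^{2T}\frac{\zeta_t(\alpha_1)\zeta_t(\alpha_2)}{\zeta_t(\beta_1)\zeta_t(\beta_2)}\,dt\to\det\Big(\frac{e(\alpha_j,\beta_k)}{\alpha_j-\beta_k}\Big)\Big/\det\Big(\frac1{\alpha_j-\beta_k}\Big).$$
Here $e(\alpha,\beta)=1$ for $\beta>0$ and $e(\alpha,\beta)=e^{\beta-\alpha}$ for $\beta<0$.

By Lemma 4(i) and Vitali's theorem, the averages converge locally uniformly for complex parameters with $\Re\beta_1>0>\Re\beta_2$. We may therefore sum over dyadic ranges and replace the average by $\mathbb E$. The range $t\le2^{-k}T$ contributes $O(2^{-k/2})$, by Cauchy–Schwarz.

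At $\alpha_1=\alpha_2=0$, $\beta_1=w$, $\beta_2=-w'$, the limit equals $e^{-w'}\big(1+ww'/(w+w')\big)$. Taking $w'=\bar w$, we see that every local limit satisfies
$$\mathbb E|F(w)|^2=1+\frac{|w|^2}{2\Re w}\qquad(\Re w>0). \tag{5.1}$$

Fix $0<b\le1$. For $U=2,4,8,\dots$ let
$$y^U(\theta)=\frac1{2\pi i}\int_{b-iU}^{b+iU}F(w)e^{\theta w}\frac{dw}{w^2},$$
and define $y_t^U$ in the same way from $F_t$. Then $y_t(\theta)-y_t^U(\theta)$ is the integral over the part of $\Gamma$ with $|\Im w|\ge U$ and over the two segments joining $b\pm iU$ to $A_{2U}\pm iU$.

The first part has $L^1$ norm $O_\theta(U^{-\kappa})$, by Proposition 3. By (2.5), the segments contribute
$$\ll U^{-2}e^{KA_{2U}}|F_t(b\pm iU)|$$
for some $K=K(\theta)$. By Cauchy–Schwarz, Lemma 2(a) and (5.1), the expectation of this is $O_{b,\theta}(U^{-1/2})$ in the limit $T\to\infty$. Thus $\mathbb E|y(\theta)-y^U(\theta)|\to0$ as $U\to\infty$, for each real $\theta$.

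By Plancherel's theorem and (5.1), $e^{-b\theta}y^U(\theta)$ converges in $L^2(d\theta\times d\mathbb P)$. Its limit must be $e^{-b\theta}y(\theta)$. Hence
$$\int_0^\infty\mathbb E|y(\theta)|^2e^{-2b\theta}d\theta=\frac1{2\pi}\int_{\mathbb R}\frac{\mathbb E|F(b+iu)|^2}{(b^2+u^2)^2}\,du=\frac1{4b^3}+\frac1{4b^2}=\int_0^\infty(\theta^2+\theta)e^{-2b\theta}d\theta .$$
By uniqueness of Laplace transforms and continuity, $\mathbb E|y(\theta)|^2=\theta^2+\theta$ for all $\theta>0$. This holds for every local limit, so (4.2) gives (2.3). ∎

## 6. Proof of Theorem 2

Assume (1.1), and let $(Z,y)$ be any local limit. Then $\mathbb E|y(\theta)|^2=\theta^2+\theta$ for $\theta>0$.

### Step 1. The Laplace transform of $y$

We show that almost surely
$$F(w)=w^2\int_0^\infty y(\theta)e^{-\theta w}\,d\theta\qquad(\Re w>0). \tag{6.1}$$
Both sides are almost surely holomorphic, so it suffices to treat one $w$. Let $b=\Re w$ and $\Theta\ge1$. Put
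$$\phi(\lambda)=(\Theta+1-\lambda)_+-(\Theta-\lambda)_+,\qquad B(z)=\sum_n\frac{\mu(n)}{n^z}\phi\Big(\frac{\log n}L\Big).$$
The Dirichlet series of $\zeta B-1$ is supported on $n>T^\Theta$. So
$$G(z)=\big(\zeta(z)B(z)-1\big)\,T^{\Theta(z-1/2)}\,\frac{z-1}z$$
is holomorphic and $O_{T,\Theta}(|z|^{1/2})$ in $\Re z\ge\frac12$. It is therefore the Poisson integral of its boundary values, which satisfy
$$|G(\tfrac12+i\tau)|\le1+|y_\tau(\Theta)|+|y_\tau(\Theta+1)|.$$

Take $z=\frac12+it+w/L$. By (2.2), the part of the Poisson integral with $|\tau-t|>\sqrt T$ is $o(1)$. The expected modulus of the rest is at most
$$\frac1{T-\sqrt T}\int_0^{T+\sqrt T}|G(\tfrac12+i\tau)|\,d\tau .$$
This is $O(\Theta)$ for large $T$, by (2.2) and (2.3). Thus
$$\limsup_{T\to\infty}\mathbb E|\zeta(z)B(z)-1|\ll\Theta e^{-b\Theta}.$$

Let $g(\lambda)=\phi(\lambda)e^{-\lambda w}$. For $\lambda\ge0$ we have $g(\lambda)=\int_0^\infty(\theta-\lambda)_+\,dg'(\theta)$. Consequently
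$$F_t(w)\,\zeta(z)B(z)=\zeta_t(0)B(z)=w^2\int_0^\Theta y_t(\theta)e^{-\theta w}d\theta+\int_{[\Theta,\Theta+1]}y_t\,dg' .$$
The measure $dg'$ has total variation $O_w(e^{-b\Theta})$ on $[\Theta,\Theta+1]$. So Lemma 4(i), (2.3), (3.4), Cauchy–Schwarz and Fatou's lemma give
$$\mathbb E\Big|F(w)-w^2\int_0^\Theta y(\theta)e^{-\theta w}d\theta\Big|^{1/2}\ll_w(\Theta e^{-b\Theta})^{1/2}.$$
Letting $\Theta\to\infty$ proves (6.1).

By stationarity, $|F(b+iu)|^2$ has the same law as $e^bZ(u)^2/|Z(ib)|^2$. Applying Plancherel's theorem to (6.1) and taking expectations, we obtain
$$\mathbb E\,\frac1{|Z(ib)|^2}\int_{\mathbb R}\frac{Z(u)^2\,du}{(u^2+b^2)^2}=\frac\pi2e^{-b}\Big(\frac1{b^3}+\frac1{b^2}\Big)\qquad(b>0). \tag{6.2}$$
Put
$$\mathcal N=\int_{\mathbb R}\frac{Z(u)^2\,du}{(1+u^2)^2}.$$
Then $\mathbb E\,\mathcal N/|Z(ib)|^2<\infty$ for every $b>0$. Bounded real translations of $Z$ change $\mathcal N$ by bounded factors.

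### Step 2. A regularized integral

Apply the Plancherel–Pólya inequality for a half-plane [Bo, §6.7] to $Z(v)/(v+i)^2$. By Lemma 5(d), it gives
$$\int_{\mathbb R}\frac{|Z(u+ib)|^2}{(1+u^2)^2}\,du\ll_H\mathcal N\qquad(|b|\le H).$$
By Cauchy's formula, $Z$, $Z'$ and $Z''$ are $O(\sqrt{\mathcal N})$ on compact sets. For $H>\max(|\Im z|,|\Im z'|)$ define
$$R(z,z')=\frac12\Big(\int_{\Im u=H}+\int_{\Im u=-H}\Big)\frac{Z(u)^2\,du}{(u-z)^2(u-z')^2},$$
with both lines oriented from left to right.

This does not depend on $H$. The function $R$ is entire and symmetric, it is real for real arguments, and its definition commutes with real translations of $Z$. On compact sets, $R$ and its first derivatives are $O(\mathcal N)$. All these implied constants are deterministic and independent of the local limit.

Write $m(x)=|Z(x)|+|Z'(x)|$. We claim that there are absolute constants $c,C>0$ with
$$R(x,x)\ge c\,\mathcal N-C\,m(x)^2\qquad(0\le x\le1). \tag{6.3}$$
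By translation it suffices to take $x=0$. Write $Z(u)=\ell(u)+u^2f(u)$, where $\ell(u)=Z(0)+Z'(0)u$ and $f$ is entire. Then
$$Z^2/u^4=f^2+(2Z\ell-\ell^2)/u^4 .$$
Move the integrals of $f^2$ to the real axis, and bound the others by Cauchy–Schwarz on $\Im u=\pm1$. This gives $R(0,0)=\int_{\mathbb R}f^2+O(m(0)\sqrt{\mathcal N})$. Since $\mathcal N\le2\int_{\mathbb R}f^2+O(m(0)^2)$, (6.3) follows.

Next, the residue theorem gives
$$\int_{\mathbb R}\frac{Z(u)^2\,du}{(u^2+b^2)^2}=R(-ib,ib)+\Re\Big(\frac{\pi Z(ib)^2}{2b^3}-\frac{\pi i\,Z(ib)Z'(ib)}{b^2}\Big).$$
Divide by $|Z(ib)|^2=Z(ib)Z(-ib)$ and take expectations. The conjugate of (4.3), with $u'=v'$, gives $\mathbb E\,Z(u)/Z(-ib)=e^{i(u+ib)/2}$. Hence
$$\mathbb E\frac{Z(ib)}{Z(-ib)}=e^{-b},\qquad\mathbb E\frac{Z'(ib)}{Z(-ib)}=\frac i2e^{-b}.$$
So the residues account for exactly the right side of (6.2). We conclude that
$$\mathbb E\,\frac{R(-ib,ib)}{|Z(ib)|^2}=0\qquad(b>0). \tag{6.4}$$

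### Step 3. Negative moments

Since $Z$ is real, of exponential type, and has only real zeros, its Hadamard product gives, for real $u,b,b'$ with $b'\neq0$,
$$\Big|\frac{Z(u+ib)}{Z(u+ib')}\Big|^2=\prod_{Z(x)=0}\frac{(u-x)^2+b^2}{(u-x)^2+b'^2}. \tag{6.5}$$
We claim that, for nonreal $v$ in any bounded set,
$$\mathbb E\frac{\mathcal N}{|Z(v)|^2}\ll\frac1{|\Im v|}. \tag{6.6}$$
By stationarity and (6.5), we may assume $v=ib$ with $b>0$ small.

By (6.3), $R(-ib,ib)\ge\frac c2\mathcal N-Cm(0)^2$. Let $\mathcal E$ be the event $Cm(0)^2>\frac c4\mathcal N$. The left side of (6.6) is finite, so (6.4) implies
$$\frac c4\,\mathbb E\frac{\mathcal N}{|Z(ib)|^2}\le C\,\mathbb E\Big[\mathbf 1_{\mathcal E}\frac{m(0)^2}{|Z(ib)|^2}\Big].$$
On $\mathcal E$, rescale so that $m(0)=1$. Then $Z''=O(1)$ on the unit disc. Since $Z(0)$ and $Z'(0)$ are real, Taylor's formula gives $|Z(ib)|\gg|Z(0)|+b$ for small $b$.

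Let $d$ be the distance from $0$ to the nearest zero. If $|Z(0)|$ is small, then $|Z'|\ge\frac12$ on a fixed interval about $0$, so $d\ll|Z(0)|$. In all cases $|Z(0)|\gg\min(1,d)$. The last expectation is therefore
$$\ll1+\mathbb E(d+b)^{-2}\ll1/b,$$
because $\mathbb P(d\le r)\le r$ by Lemma 5(b). This proves (6.6).

Let $\mathcal X$ be the set of zeros of $Z$ in $[0,1]$. Expanding $Z$ about each zero shows that
$$\liminf_{b\to0^+}\ b\int_{-1}^2\frac{du}{|Z(u+ib)|^2}\ge\pi\sum_{x\in\mathcal X}\frac1{Z'(x)^2},$$
where a multiple zero contributes $+\infty$. By (6.6), Fatou's lemma and stationarity, all zeros are almost surely simple, and
$$\mathbb E\sum_{x\in\mathcal X}\frac{\mathcal N}{Z'(x)^2}\ll1 . \tag{6.7}$$

### Step 4. An identity for the zeros

Define the random meromorphic function
$$\psi(v)=\sum_{x\in\mathcal X}\frac{R(x,x+v)}{Z'(x)\,Z(x+v)}.$$
Its poles lie at differences of zeros of $Z$. It is real at all other real points.

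**Proposition 6.** *For nonreal $v$ in any bounded set, $\mathbb E|\psi(v)|\ll|\Im v|^{-2}$. For $\Im v>0$,*
$$\mathbb E\,\psi(v)=i\,\frac{2\sin(v/2)-v\cos(v/2)}{v^3}. \tag{6.8}$$

*Proof.* By symmetry assume $h=\Im v>0$. Let $n=|\mathcal X|$. For $0\le u\le1$, (6.5) gives, with $c'>0$ depending only on the bounded set,
$$|Z(u+v)|^2\ge(1+c'h^2)^n\,|Z(u+v-ih/2)|^2\ge c'h^2n\,|Z(u+v-ih/2)|^2 .$$
Let $\mathcal D$ be the $h/4$-neighbourhood of the segment $[0,1]+v-ih/2$. By subharmonicity,
$$\sum_{x\in\mathcal X}|Z(x+v)|^{-2}\ll h^{-2}\max_{0\le u\le1}|Z(u+v-ih/2)|^{-2}\ll h^{-4}\iint_{\mathcal D}|Z|^{-2}.$$
The area of $\mathcal D$ is $O(h)$, so (6.6) gives $\mathbb E\sum_{x\in\mathcal X}\mathcal N|Z(x+v)|^{-2}\ll h^{-4}$. Now (6.7) and Cauchy–Schwarz give the first assertion.

By the theorems of Fubini and Morera, $\mathbb E\psi$ is holomorphic in $\Im v>0$. So it suffices to prove (6.8) for $v=2ib$ with $0<b<1$. Integrate
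$$k(z)=\frac{R(z,z+v)}{Z(z)Z(z+v)}$$
counterclockwise around the rectangle $0\le\Re z\le1$, $-b\le\Im z\le1$. Almost surely the result is $2\pi i\,\psi(v)$. We take expectations on each side of the rectangle.

On the vertical sides, $\mathbb E|k(z)|\ll_b|\Im z|^{-1/2}$ by (6.6) and Cauchy–Schwarz. Their contributions are thus integrable, and cancel by stationarity. On the bottom side, $\mathbb Ek(z)=0$ by (6.4).

On the top side, (6.6) justifies Fubini's theorem, and (4.3) gives, for large $H$,
$$\mathbb Ek(z)=\frac12\Big(\int_{\Im u=H}+\int_{\Im u=-H}\Big)\frac{e^{-iu}\,du}{(u^2-v^2/4)^2}=-\pi i\,\Sigma .$$
Here we closed both contours downward, and $\Sigma$ is the sum of the residues at $\pm v/2$:
$$\Sigma=e^{-iv/2}\Big(-\frac i{v^2}-\frac2{v^3}\Big)+e^{iv/2}\Big(-\frac i{v^2}+\frac2{v^3}\Big).$$
The top side runs from right to left, so $2\pi i\,\mathbb E\psi(v)=\pi i\,\Sigma$. This is (6.8). ∎

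### Step 5. Proof of (a)

Let $0<\delta\le1$. For $x\in\mathcal X$ put
$$X_x=\frac{\mathcal N}{Z'(x)^2},\qquad r_x=\frac{R(x,x)}{Z'(x)^2},\qquad q_x=\frac{i\delta\,Z'(x)}{Z(x+i\delta)} .$$
By Step 2 we have $X_x\gg1$, $|r_x|\ll X_x$ and $r_x\ge cX_x-C$. By (6.5),
$$|q_x|^2=\prod_{x'\ne x}\Big(1+\frac{\delta^2}{(x-x')^2}\Big)^{-1}\le1, \tag{6.9}$$
where $x'$ runs over the zeros of $Z$. Taylor's formula then gives
$$|1-q_x|\le|q_x^{-1}-1|\ll\delta\sqrt{X_x}\ll\delta X_x . \tag{6.10}$$

We have $R(x,x+i\delta)=R(x,x)+O(\delta\mathcal N)$. The right side of (6.8) is bounded for $|v|\le1$. So (6.7) and (6.8) give
$$\mathbb E\sum_{x\in\mathcal X}r_xq_x=i\delta\,\mathbb E\psi(i\delta)+O(\delta)=O(\delta).$$
Letting $\delta\to0$, dominated convergence shows that $\mathbb E\sum r_x=0$. Therefore
$$\mathbb E\sum_{x\in\mathcal X} r_x(1-\Re q_x)=O(\delta).$$
Also $1-\Re q_x\ge0$, and $\mathbb E\sum(1-\Re q_x)\ll\delta$ by (6.10) and (6.7). Since $cX_x\le r_x+C$, we obtain
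$$\mathbb E\sum_{x\in\mathcal X}X_x(1-\Re q_x)\ll\delta .$$

Suppose $x$ has another zero within distance $\delta$. Then $|q_x|\le2^{-1/2}$ by (6.9). By Rolle's theorem, $|Z'(x)|\ll\delta\sqrt{\mathcal N}$, so $X_x\gg\delta^{-2}$. Hence the number $\nu$ of such $x\in\mathcal X$ satisfies
$$\mathbb E\,\nu\ll\delta^3,$$
with an absolute constant.

Now choose a sequence $T\to\infty$ realizing the upper limit in (a), and pass to a local limit. Let $\nu_t$ count, with multiplicity, the zeros of $Z_t$ in $[0,1]$ that are multiple or lie within $\delta$ of another zero. By Hurwitz's theorem this count is upper semicontinuous. By Jensen's formula and Lemma 4(i) it has bounded second moment. So $\limsup\mathbb E\nu_t\le\mathbb E\nu$.

Each $n$ counted in (a) with $\sqrt T\le\gamma_n\le T-1$ contributes at least $1/(TL)$ to $\mathbb E\nu_t$. Since $N(T)\sim TL/2\pi$, part (a) follows.

### Step 6. Proof of (b)

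Suppose that almost surely no two zeros of $Z$ differ by a number in $(\alpha,\beta)$. Take $\alpha<\alpha'<\beta'<\beta$, and let $\Delta$ be the closed disc with diameter $[\alpha',\beta']$. Almost surely
$$\psi^*(v)=(v-\alpha')^2(v-\beta')^2\,\psi(v)$$
is holomorphic near $\Delta$ and real on its diameter.

On $\partial\Delta$ we have $|v-\alpha'||v-\beta'|=(\beta'-\alpha')|\Im v|$. So $\mathbb E|\psi^*|$ is bounded on $\partial\Delta$, by Proposition 6. By Cauchy's formula and Fubini's theorem, $\mathbb E\psi^*$ is holomorphic inside $\Delta$ and real on $(\alpha',\beta')$.

By (6.8) and the identity theorem,
$$\mathbb E\psi^*(v)=i\,(v-\alpha')^2(v-\beta')^2\,\frac{2\sin(v/2)-v\cos(v/2)}{v^3}$$
inside $\Delta$. On $(\alpha',\beta')$ this is purely imaginary and not identically zero, a contradiction.

By stationarity, there is thus a probability $p_0>0$ that $Z$ has zeros $x\in(0,1)$ and $x'$ with $x-x'\in(\alpha,\beta)$.

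Apply this to a local limit along a sequence realizing the lower limit in (b). By Hurwitz's theorem, $Z_t$ has such a pair of zeros with probability at least $p_0-o(1)$. Then $x=(t-\gamma_n)L$ for some $n$ counted in (b). Each $n$ accounts for a set of $t$ of measure at most $1/L$. So at least $(p_0-o(1))TL$ indices are counted, which proves (b). ∎

## References

[Ba] W. D. Banks, *The Alpöge–Claude proof of the Riemann hypothesis*, arXiv:2612.09198.

[BG] S. Bettin and S. M. Gonek, *The θ=∞ conjecture implies the Riemann hypothesis*, Mathematika 63 (2017), 29–33.

[Bo] R. P. Boas, *Entire Functions*, Academic Press, 1954.

[BH] A. Bondarenko and W. Heap, *Half-sized gaps between zeros of the Riemann zeta function*, arXiv:2610.26038.

[BFH] H. M. Bui, A. Florea and A. Heycock, *Small values of the Riemann zeta-function near the critical line*, arXiv:2610.27591.

[CNN] R. Chhaibi, J. Najnudel and A. Nikeghbali, *The circular unitary ensemble and the Riemann zeta function: the microscopic landscape and a new approach to ratios*, Invent. Math. 207 (2017), 23–113.

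[Co1] J. B. Conrey, *More than two fifths of the zeros of the Riemann zeta function are on the critical line*, J. Reine Angew. Math. 399 (1989), 1–26.

[Co2] J. B. Conrey, *L-functions and random matrices*, arXiv:math/0005300.

[CS] J. B. Conrey and N. C. Snaith, *Applications of the L-functions ratios conjectures*, Proc. London Math. Soc. 94 (2007), 594–646.

[DWZ] A. Dong, N. Wattanawanichkul and A. Zaharescu, *The θ=∞ conjecture and the Riemann hypothesis for automorphic L-functions*, arXiv:2605.24363.

[Fa] D. W. Farmer, *Long mollifiers of the Riemann zeta-function*, Mathematika 40 (1993), 71–87.

[Ha] A. J. Harper, *Sharp conditional bounds for moments of the Riemann zeta function*, arXiv:1305.4618.

[LR] J. C. Lagarias and B. Rodgers, *Higher correlations and the Alternative Hypothesis*, arXiv:1905.12123.

[Le] N. Levinson, *More than one third of zeros of Riemann's zeta-function are on σ=1/2*, Adv. Math. 13 (1974), 383–436.

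[MM] H. Maier and H. L. Montgomery, *The sum of the Möbius function*, Bull. London Math. Soc. 41 (2009), 213–226.

[Ra] M. Radziwiłł, *Limitations to mollifying ζ(s)*, arXiv:1207.6583.

[Ro] B. Rodgers, *Tail bounds for counts of zeros and eigenvalues, and an application to ratios*, Comment. Math. Helv. 92 (2017); arXiv:1502.05658.

[So1] K. Soundararajan, *Partial sums of the Möbius function*, J. Reine Angew. Math. 631 (2009), 141–152.

[So2] K. Soundararajan, *Moments of the Riemann zeta function*, Ann. of Math. 170 (2009), 981–993.

[Ti] E. C. Titchmarsh, *The Theory of the Riemann Zeta-Function*, 2nd ed., revised by D. R. Heath-Brown, Oxford University Press, 1986.

[Xu] Y. Xu, *Simple zeros of the Riemann zeta-function: a local multiplicity test and long mixed moments*, arXiv:2611.34546.
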